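\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\qed{\quad \vrule height7.5pt width4.17pt depth0pt}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Rh}{\widehat{\mathbf{R}}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\pf}{\noindent\textbf{Proof.} }

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The heat equation with time-independent L\'evy noise, and the continuum
limits of the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the operator $\Delta+\dot L$ on the torus, where $\dot L$ is a
L\'evy white noise in space. No Wick product is used. In dimension 2 every
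L\'evy noise is allowed. In dimension 3 we allow pure jump noises whose small
jumps are summable to the power $3/2$. For one-sided stable noise of index $p$,
the renormalized heat equation converges for all $p$ in dimension 2, and exactly
for $p<3/2$ in dimension 3. In dimension 2 we also prove a converse. These
operators are the only continuum limits of the lattice Anderson model with
i.i.d.\ potentials, and we find their exact domains of attraction.
\end{abstract}

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{spde}
\frac{\partial u}{\partial t}=\Delta u+u\,\dot L(x),\qquad u(0,x)=u_0(x),
\end{equation}
where $\dot L$ is a L\'evy white noise that does not vary in time.
\begin{assumption}
The variable $x$ lies in the torus $\T=\R^d/\mathbf{Z}^d$, and $d=2$ or $d=3$.
\end{assumption}
The noise has atoms, and in these dimensions $u$ should be infinite at each of
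them. So the product in (\ref{spde}) has no obvious meaning.

Mueller, Mytnik and Stan \cite{mms} studied a modified equation, with one-sided
stable noise of index $p$ on a bounded domain. As Hu \cite{hu} had done for
Gaussian noise, they expanded $u$ in multiple integrals and deleted terms in
which an atom is visited repeatedly. For $p\ge1$ they deleted all such terms, and
found a solution when $p<1+2/d$. For $p<1$ they deleted only consecutive visits.
They regarded this as a first step, after which the singular terms should be put
back.

For Gaussian noise, the unmodified equation is now well understood. Its
solution in $d=2$ was an early success of regularity structures \cite{hai} and
paracontrolled distributions \cite{gip}. The corresponding operator, the
continuous Anderson Hamiltonian, was built by Allez and Chouk \cite{ac} for $d=2$
and by Labb\'e \cite{lab} for $d\le3$. See \cite{mvz} for other subcritical
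potentials. For $d=2$, Chouk, Gairing and Perkowski \cite{cgp} derived the
Gaussian model from lattice potentials with more than six moments; see also
\cite{mp}. These theories need a noise of H\"older regularity above $-2$. A point
mass has regularity $-d$, so they do not cover a noise with jumps.

Isolated atoms can be treated as point interactions \cite{aghh}, and this has
been done for Poisson configurations by Kaminaga, Mine and Nakano \cite{kmn}.
But the atoms of a stable noise are dense, and for $p\ge1$ their masses are not
summable. There is also a good theory for L\'evy noise which is white in time
\cite{bl,bcl}. In that case no atom can be visited twice.

Here we restore the singular terms. We start on the lattice $\Lambda_N\subset\T$
of mesh $1/N$, with the nearest neighbor Laplacian $\Delta_N$. The lattice
Anderson model is
\begin{equation}\label{HN}
H_N=\Delta_N+V_N,\qquad V_N(x)=N^dv_x,
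\end{equation}
where the $v_x$ are i.i.d.\ real random variables whose law may depend on $N$.
Thus $v_x$ is the mass of the potential at $x$. Let $g_N$ be the diagonal value of
the kernel of $(1-\Delta_N)^{-1}$. It is $(2\pi)^{-1}\log N+O(1)$ if $d=2$, and of
order $N$ if $d=3$. Consecutive visits to $x$ contribute
$v_x+g_Nv_x^2+g_N^2v_x^3+\cdots$. This suggests the renormalized mass
\begin{equation}\label{omega}
\omega_x=\frac{v_x}{1-g_Nv_x}\ \in\ \Rh=\R\cup\{\infty\},
\end{equation}
which is the usual renormalization for a point interaction \cite{aghh}.
We will show that for $d=2$, the operators $H_N$ converge exactly when the
$\omega_x$ satisfy Gnedenko's criterion for convergence to an infinitely divisible
law, read on the circle $\Rh$. This is a L\'evy--Khintchine theorem for the
Anderson model. Nothing is assumed beforehand about the laws of the $v_x$.

The main idea is that a determinant is linear in each row. By Fredholm's formula,
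the resolvent of $H_N$ is a ratio of two determinants, and in neither of them does
a site occur twice. So the resolvent, with all its singular terms, is a
\emph{ratio} of two series of off-diagonal multiple integrals, of the kind used in
\cite{mms}. We pass to the limit in these series term by term, as is done for
disordered systems in \cite{csz} and, with heavy tails, in \cite{bl,gom}. An
orthogonal expansion of a random determinant was used in a similar spirit for
random matrices in \cite{bcg}.

\section{Theorems}

A L\'evy noise is described by its \emph{characteristics} $(b,\kappa)$, where
$b\in\R$ and
\[
\kappa(dy)=\sigma^2\delta_0(dy)+\frac{y^2}{1+y^2}\,\nu(dy)
\]
is a finite measure on $\Rh$. Here $\sigma^2$ is the Gaussian variance and $\nu$ is
the L\'evy measure. Atoms of mass $\infty$ are allowed; details are in Section
\ref{noise}. We call the noise \emph{admissible} if $d=2$, or if
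\[
d=3,\qquad \sigma=0,\qquad \int_{|y|\le1}|y|^{3/2}\nu(dy)<\infty .
\]
Write $v,\omega$ for $v_0,\omega_0$. We use two conditions on the potentials.
\begin{itemize}
\item[(A)] As $N\to\infty$,
\[
N^dE\Big[\frac{\omega}{1+\omega^2}\Big]\to b,\qquad
N^d\frac{y^2}{1+y^2}P(\omega\in dy)\to\kappa(dy)\quad\mbox{weakly on }\Rh .
\]
If $d=3$, then also
$\lim_{\epsilon\to0}\limsup_N N^3E[|\omega|^{3/2};|\omega|\le\epsilon]=0$.
\item[(B)] $\lim_{K\to\infty}\limsup_N N^dP\big(v>1/(g_N-K)\big)=0$.
\end{itemize}
The \emph{canonical potentials} of a noise $L$ are given by $\omega_x=L(Q_x)$, where
$Q_x=x+[0,1/N)^d$. That is, $v_x=L(Q_x)/(1+g_NL(Q_x))$.

\begin{theorem}\label{t1}
Let $L$ be an admissible noise with characteristics $(b,\kappa)$. There is a random
self-adjoint operator $H$ on $L^2(\T)$, which is a measurable function of the noise,
with the following properties.
\begin{itemize}
\item[(a)] For any potentials satisfying (A), $(i-H_N)^{-1}\to(i-H)^{-1}$ in law, in
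the Hilbert--Schmidt norm.
\item[(b)] The canonical potentials satisfy (A), and for them the convergence holds
in probability.
\item[(c)] $H$ is not deterministic unless $\kappa=0$.
\end{itemize}
\end{theorem}
The resolvent of $H$ is given explicitly by (\ref{formula}). When $H$ is bounded
above, the solution of (\ref{spde}) is $u(t)=e^{tH}u_0$.

\begin{theorem}\label{t2}
(a) If (A) and (B) hold, then $H$ is almost surely bounded above, $e^{tH}$ preserves
positivity, and $e^{tH_N}\to e^{tH}$ in law, in operator norm, locally uniformly in
$t>0$. If $L$ is admissible and has no negative jumps, then its canonical potentials
satisfy (B), and the convergence holds in probability. This covers one-sided stable
noise for all $p\in(0,2)$ if $d=2$, and for $p<3/2$ if $d=3$.

(b) Let $d=3$, and let $L$ be centered one-sided stable noise of index
$p\in[3/2,2)$. Take the canonical potentials, and let $u_N(t)=e^{tH_N}1$. Then for
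each $t>0$, in probability,
\[
\|u_N(t)\|_1\to\infty\qquad\mbox{and}\qquad \|u_N(t)\|_1/\|u_N(t)\|_2\to0 .
\]
So no scalar multiples of $u_N(t)$, random or not, have a nonzero limit in $L^2$.
\end{theorem}

\begin{theorem}\label{t3}
Let $d=2$, and let the laws of the $v_x$ be arbitrary. The following are equivalent.
\begin{itemize}
\item[(i)] $(i-H_N)^{-1}$ converges in law, in the weak operator topology, to
$(i-H')^{-1}$ for some random self-adjoint operator $H'$ on $L^2(\T)$.
\item[(ii)] Condition (A) holds for some $(b,\kappa)$.
\end{itemize}
In this case $H'$ has the law of the operator $H$ of Theorem \ref{t1}. Every pair
$(b,\kappa)$ occurs, and different pairs give different laws.
\end{theorem}

In the Gaussian theory one renormalizes by subtracting a constant. Theorem \ref{t3}
shows that this cannot replace (\ref{omega}).

\begin{corollary}\label{cor}
Let $d=2$, let $L$ be centered one-sided stable noise of index $p\in(1,2)$, and let
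$V_N(x)=N^2L(Q_x)-c_N$. Then (i) fails for every choice of constants $c_N$.
\end{corollary}

\noindent\textbf{Remarks:}
\begin{enumerate}
\item If $L$ is a finite sum of atoms, then (\ref{krein}) converges to Krein's
formula, and $H$ is the classical operator with point interactions. If $d=2$ and
$V_N=N\eta-g_N$, where $\eta$ is bounded with mean 0 and variance 1, then (A) holds
with $(b,\kappa)=(0,\delta_0)$. Up to an additive constant, this is the Gaussian
limit of \cite{cgp}.
\item Theorem 1 of \cite{mms} requires $p<\frac12+\frac1{d-2}$ when $d\ge5$. At $d=3$
this expression equals our threshold $3/2$. Both conditions come from pairs of
nearby atoms.
\item For $d=3$ we do not classify all limits, and Theorem \ref{t2}(b) concerns only
the canonical potentials.
\end{enumerate}

\section{Basic Definitions}

We write
\[
h=N^{-d},\qquad q=\frac d{d-1},\qquad \psi(s)=\min(s,s^2).
\]
Thus $q=2$ if $d=2$, and $q=3/2$ if $d=3$. For $f$ in a Hilbert space, $[f]_K$ is the
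nearest point to $f$ in the closed ball of radius $K$ about 0. The letters $c,C$ denote
positive constants which may change between formulas. They do not depend on $N$ or on
the parameter $\mu$ below. In all statements $N$ may be restricted to a subsequence.

A function on $\Lambda_N$ is identified with a function on $\T$ which is constant on
the cells $Q_x$. Resolvents and other functions of lattice operators are extended by
zero on the orthogonal complement. Kernels are taken with respect to Lebesgue
measure, so a lattice convolution operator acts by
$\Gamma f(x)=h\sum_{x'}\Gamma(x-x')f(x')$. Its Hilbert--Schmidt norm is the $L^2$ norm
$\|\Gamma\|_2$ of its kernel. Its eigenvalue on $e_k(x)=e^{2\pi ik\cdot x}$, for
$k\in\mathbf{Z}^d\cap(-N/2,N/2]^d$, is denoted by $\hat\Gamma(k)$. Put
\[
\Delta_Nf(x)=N^2\sum_{x'\sim x}(f(x')-f(x)),\qquad R_N(\lambda)=(\lambda-H_N)^{-1},
\]
\[
G_{N,\lambda}=(\lambda-\Delta_N)^{-1},\qquad G_\lambda=(\lambda-\Delta)^{-1},\qquad
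a_N(\lambda)=G_{N,\lambda}(0)-g_N .
\]
The following routine facts are verified in the appendix.

\begin{lemma}\label{green}
Let $\mu\ge1$, let $\lambda=\mu$ or $\lambda=i\mu$, and write $G=G_{N,\lambda}$.
\begin{itemize}
\item[(i)] $|\hat G(k)|\le C/(\mu+|k|^2)$ and $\|G\|_2^2\le C\mu^{d/2-2}$. As $N\to\infty$,
$G\to G_\lambda$ in Hilbert--Schmidt norm.
\item[(ii)] If $d=2$, then $\|G\|_4^4\le C/\mu$ and $\|G\|_8\le C$. If $d=3$, then
$\int_\T\psi(s|G|^2)\le Cs^{3/2}$ for all $s\ge0$.
\item[(iii)] $a_N(\lambda)$ has a limit $a(\lambda)$. Up to an error $O(e^{-c\sqrt\mu})$,
it equals $c_2-(4\pi)^{-1}\log\lambda$ if $d=2$, and $c_3-(4\pi)^{-1}\sqrt\lambda$ if
$d=3$, where $c_2,c_3\in\R$.
\item[(iv)] If $d=3$, then $|G_{N,\mu}(x)-G_{N,1}(x)|\le C\sqrt\mu$ for all $x$, and
$G_{N,1}(x)\ge c_0/|x|$ for $x\in\Lambda_N\setminus\{0\}$, where $c_0>0$.
\end{itemize}
\end{lemma}

\section{The Noise}\label{noise}

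Let $W$ be Gaussian white noise on $\T$. Let $Y$ be an independent Poisson measure on
$\T\times(\Rh\setminus\{0\})$ with intensity $dx\,\nu(dy)$ and atoms $(x^{(j)},y_j)$. By the
noise we mean the pair $(\sigma W,Y)$. Set
\[
L(Q)=b|Q|+\sigma W(Q)+\lim_{\eta\to0}\int_Q\int_{|y|>\eta}
\Big(y\,Y(dx\,dy)-\frac y{1+y^2}\,dx\,\nu(dy)\Big).
\]
This is $\infty$ if $Q$ contains an atom of infinite mass, and then the canonical
potential is $v_x=1/g_N$. If $L(Q_x)$ happens to equal $-1/g_N$, we add $e^{-N}$ to it, so
that $v_x$ is finite. This affects nothing below.

For $a\in\mathbf{C}\setminus\R$, the function $\phi_a(y)=y/(1-ay)$ is smooth on $\Rh$. Define
\begin{align}
M^a(Q)&=\sigma W(Q)+\int_Q\int\phi_a(y)\big(Y(dx\,dy)-dx\,\nu(dy)\big),\nonumber\\
\beta(a)&=b+\int_{\Rh}\frac{a+y}{1-ay}\,\kappa(dy).\label{beta}
\end{align}
Thus $M^a$ is a centered, square integrable, complex noise.

\begin{lemma}\label{lnoise}
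(i) Assume (A). Let $a_N\to a\notin\R$ and $\tau_x=\phi_{a_N}(\omega_x)$. Then
$N^dE\tau_x\to\beta(a)$, and $\sum_{x\in Q}(\tau_x-E\tau_x)\to M^a(Q)$ in law, jointly for all
dyadic cubes $Q$ and countably many sequences $a_N$.

(ii) The canonical potentials of an admissible noise satisfy (A), and for them the
convergence in (i) holds in probability. If there are no negative jumps, they satisfy (B).
\end{lemma}

\pf (i) A function $F\in C^2(\Rh)$ can be written as
\[
F(y)=F(0)+F'(0)\frac y{1+y^2}+\tilde F(y)\frac{y^2}{1+y^2},
\]
where $\tilde F$ is continuous and $\|\tilde F\|_\infty\le C\|F\|_{C^2}$. So if $F_N\to F$ in $C^2$, then
\[
N^d\big(EF_N(\omega)-F_N(0)\big)\to bF'(0)+\int\tilde F\,d\kappa .
\]
Taking $F_N=\phi_{a_N}$ gives the first claim. Taking
$F_N=\exp(i\,\mathrm{Re}\sum_jz_j\phi_{a_N^j})$, with $z_j\in\mathbf C$, gives convergence of the joint
characteristic functions. Disjoint cubes are independent.

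(ii) The variable $L(Q_x)$ has the law of a L\'evy process at time $h$, sent to $\infty$ at
rate $\nu(\{\infty\})$. The first two limits in (A) follow from the formula for its generator.

Let $L^\eta$ be $L$ without the atoms with $|y_j|>\eta$. A cell contains such an atom with
probability at most $h\nu(|y|>\eta)$. If $d=3$, the Burkholder--Davis--Gundy inequality and
the bound $(\sum y_j^2)^{3/4}\le\sum|y_j|^{3/2}$, applied to $L^\eta$, give
\[
\limsup_NN^3E[|\omega|^{3/2};|\omega|\le\epsilon]\le
C\int_{|y|\le\eta}|y|^{3/2}\nu(dy)+\epsilon^{3/2}\nu(|y|>\eta).
\]
Letting $\epsilon\to0$ and then $\eta\to0$ gives the rest of (A).

Now consider $\sum_{x\in Q}\tau_x$. The finitely many cells with an atom larger than $\eta$
contribute $\sum\phi_a(y_j)$ in the limit. In the others we use
$\phi_{a_N}(y)=y+a_Ny^2+O(|y|^3)$. The sum of $L^\eta(Q_x)^2$ converges in probability to the
quadratic variation of $L^\eta$ on $Q$, and $P(\max_x|L^\eta(Q_x)|>2\eta)\to0$. Letting $N\to\infty$ and
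then $\eta\to0$, we get $\sum_{x\in Q}\tau_x\to M^a(Q)+\beta(a)|Q|$ in probability.

Finally, suppose there are no negative jumps. Then $Ee^{-sL^1(Q_x)}\le e^{Chs^q}$ for $s\ge1$.
For large $N$, the event in (B) implies $\omega<-1/g_N$. With $s=N^{d-1}$, we see that its probability is at
most $C\exp(-N^{d-1}/g_N)=o(N^{-d})$. \qed

\section{Multiple Stochastic Integrals}\label{multiple}

\subsection{Two determinants}

In this section $N$ is fixed. Let $\xi_x$, $x\in\Lambda_N$, be bounded, centered, i.i.d.\ complex
random variables. Let $\Gamma$ and $\Phi$ be convolution kernels, with $\Gamma$ even. For
$S\subset\Lambda_N$, write $\xi_S=\prod_{x\in S}\xi_x$ and $\Gamma_S=[\Gamma(x-x')]_{x,x'\in S}$. If $f$ takes
values in a Hilbert space, its discrete multiple integral is
\[
J_n(f)=\sum_{|S|=n}\xi_Sf(S).
\]
We need two integrands. One is $\det\Gamma_S$. The other is the Hilbert--Schmidt operator
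$k(S)$ with kernel
\[
k(S)(z,z')=\sum_{x,x'\in S}\Phi(z-x)\,(\mathrm{adj}\,\Gamma_S)_{xx'}\,\Phi(x'-z'),
\]
where adj is the adjugate matrix, equal to 1 if $|S|=1$. Set
\[
\cD_n=(-1)^nJ_n(\det\Gamma_S),\qquad \cN_n=(-1)^{n-1}J_n(k),
\]
\[
\cD=1+\sum_{n\ge1}\cD_n,\qquad \cN=\cN[\Phi]=\sum_{n\ge1}\cN_n .
\]
Let $X$ be multiplication by $h^{-1}\xi_x$, so that $X\Gamma$ has the matrix $[\xi_x\Gamma(x-x')]$. Then
\begin{equation}\label{fred}
\cD=\det(I-X\Gamma),\qquad \cN=\cD\cdot\Phi(I-X\Gamma)^{-1}X\Phi\quad\mbox{if }\cD\ne0 .
\end{equation}
The first identity is the expansion in principal minors. For the second, border the matrix
$I-X\Gamma$ with the row $(\Phi(z-x))_x$, the column $(-\xi_x\Phi(x-z'))_x$, and a zero in the corner.
Expanding its determinant in the same way gives $\cN(z,z')$. The Schur complement formula
gives the right side.

\subsection{The main estimate}

Let $m=N^dE|\xi_x|^2$. Let $\rho$ be the product of counting measure on $\Lambda_N$ and the law of
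$\xi_x$. For two points $(x,\xi)$ and $(x',\xi')$, put
\[
\alpha=|\xi|\,|\xi'|\,|\Gamma(x-x')|^2 .
\]
Let $\theta$ be the largest of the four numbers
\begin{equation}\label{theta}
m\|\Gamma\|_2^2,\quad m|\Gamma(0)|^2,\quad
\mathop{\mathrm{ess\,sup}}_{(x,\xi)}\int\psi(\alpha)\,d\rho(x',\xi'),\quad
\Big(\iint\psi(\alpha)\,d\rho\,d\rho\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{main}
There are universal constants $C$ and $\theta_0>0$ such that if $\theta\le\theta_0$, then for all $n\ge1$,
\[
E|\cD_n|\le(C\theta)^{n/2},\qquad
E\|\cN_n\|_{HS}\le C\sqrt m\,\|\Phi\|_2^2\,(C\theta)^{(n-1)/2}.
\]
\end{lemma}

A second moment would involve $\|\Gamma\|_4$, which is unbounded in $N$ when $d=3$. So we use a weight
that discounts close pairs.

\medskip
\pf Let $\alpha_{xx'}$ be the value of $\alpha$ at $(x,\xi_x)$, $(x',\xi_{x'})$, and set
\[
w_x=\max\Big(1,\max_{x'\ne x}\alpha_{xx'}\Big)^{1/2},\qquad w=\prod_{x\in\Lambda_N}w_x .
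\]
By a \emph{graph} we mean a directed graph on $\{1,\dots,n\}$ in which each vertex has at most one
outgoing edge. Each component consists of a root or a cycle, with trees directed toward it. We will
bound expected sums over sets $S$ of size $n$ by $1/n!$ times integrals against $\rho^{\otimes n}$. The
vertices of the trees are integrated one at a time, starting with those that have no incoming edge.
For a cycle of length at least 2, we use the fact that the trace of a product of two or more operators
is at most the product of their Hilbert--Schmidt norms.

\textbf{Step 1: $Ew\le2$.} Let $\alpha^*=\sqrt\alpha\,\one(\alpha>1)$. Then
$w\le\prod_x(1+\sum_{x'\ne x}\alpha^*_{xx'})$. Expanding the product gives 1 plus a sum over graphs with no
loops and no isolated vertices, with a factor $\alpha^*$ for each edge. There are at most $n^n$ such graphs on
$n$ vertices. Note that $\alpha^*\le(\alpha^*)^2\le\psi(\alpha)$. So integrating a tree vertex gives at most $\theta$,
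and a cycle of length $\ell$ gives at most $\theta^\ell$. In a component with a root, we stop when one edge is left,
and its two endpoints give at most $\theta^2$. Hence, if $e\theta\le1/2$,
\[
Ew\le1+\sum_{n\ge2}\frac{n^n}{n!}\theta^n\le1+\sum_{n\ge2}(e\theta)^n\le2 .
\]

\textbf{Step 2: Symmetrization.} Let $\xi'$ be an independent copy of $\xi$, and let $\varepsilon$ be an
independent random sign. For convex $F$,
\[
EF(\xi)\le EF(\xi-\xi')=EF(\varepsilon(\xi-\xi'))\le EF(2\varepsilon\xi).
\]
The norm of $J_n(f)$ is convex in each $\xi_x$, so we may apply this at each site. Next use the
orthogonality of the products of signs, and then the Cauchy--Schwarz inequality with Step 1. We get
\begin{equation}\label{sym}
E\|J_n(f)\|\le2^nE\Big(\sum_{|S|=n}|\xi_S|^2\|f(S)\|^2\Big)^{1/2}
\le2^n\Big(2E\sum_{|S|=n}\frac{|\xi_S|^2\|f(S)\|^2}{w}\Big)^{1/2}.
\end{equation}

\textbf{Step 3: The determinant.} By Hadamard's inequality,
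\[
\frac{|\xi_S|^2|\det\Gamma_S|^2}{w}\le\prod_{x\in S}\ \sum_{x'\in S}\frac{|\xi_x|^2|\Gamma(x-x')|^2}{w_x}.
\]
The right side is a sum over the $n^n$ graphs in which every vertex has an outgoing edge. At tree
vertices and loops we use $w_x\ge1$. They give $m\|\Gamma\|_2^2\le\theta$ and $m|\Gamma(0)|^2\le\theta$ respectively.
Around a cycle of length $\ell\ge2$, the numerators multiply to $\prod\alpha_{xx'}$, and
\[
\frac{\alpha_{xx'}}{w_x}\le\frac{\alpha_{xx'}}{\max(1,\alpha_{xx'})^{1/2}}=\psi(\alpha_{xx'})^{1/2}.
\]
So the cycle gives at most $\theta^\ell$. The last expectation in (\ref{sym}) is therefore at most
$n^n\theta^n/n!\le(e\theta)^n$.

\textbf{Step 4: The numerator.} Hadamard's inequality for the $n^2$ cofactors gives
\begin{equation}\label{cof}
\|k(S)\|_{HS}^2\le n^3\|\Phi\|_2^4\sum_{x_0\in S}\ \prod_{x\in S\setminus\{x_0\}}\ \sum_{x'\in S}|\Gamma(x-x')|^2 .
\end{equation}
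This is a sum over $n^n$ graphs with exactly one root. The root gives $\int|\xi|^2d\rho=m$, and the other
vertices are treated as in Step 3. The last expectation in (\ref{sym}) is at most
$n^3e^n\|\Phi\|_2^4\,m\,\theta^{n-1}$. \qed

\section{A Framework for the Equation}\label{frame}

\subsection{The lattice resolvent}

Assume (A). We take $\mu$ large, and then $N$ large depending on $\mu$. Write $G=G_{N,\lambda}$ and
$a_N=a_N(\lambda)$. There are two cases.

\textbf{The complex case:} $\lambda=i\mu$.

\textbf{The real case:} $\lambda=\mu$, so that $a_N<0$. Here we also assume (B), and we replace $v_x$ by 0
whenever $v_x>1/(g_N-|a_N|/2)$. Since $|a(\mu)|\to\infty$, the expected number of replacements tends to 0 as
$N\to\infty$ and then $\mu\to\infty$.

\medskip
In both cases define
\[
\tau_x=\frac{v_x}{1-G(0)v_x}=\frac{\omega_x}{1-a_N\omega_x},\qquad
\beta_N=N^dE\tau_x,\qquad \xi_x=\tau_x-E\tau_x .
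\]
Let $G^\circ=G-hG(0)I$. Its kernel is that of $G$, except that $G^\circ(0)=0$. Put
\[
U=(I-\beta_NG^\circ)^{-1},\qquad\Gamma=G^\circ U,\qquad\Phi=GU,\qquad F=G+\beta_NG^2U .
\]
From now on $m,\theta,\cD$ and $\cN$ refer to these choices.

\begin{lemma}\label{small}
We have $|\xi_x|\le C$ and $\|U\|\le2$. The bounds of Lemma \ref{green}(ii) hold for $\Gamma$, and
$\|\Gamma\|_2^2\le C\mu^{d/2-2}$. If $d=2$, then
\[
|\beta_N|+m\le C\log^2\mu,\qquad\theta\le C\mu^{-1/2}\log^2\mu .
\]
If $d=3$, then $|\beta_N|\le C\mu^{1/4}$, $m\le C$, and $\lim_{\mu\to\infty}\limsup_N\theta=0$. In the real
case, $1+G(0)\tau_x>0$ for all $x$.
\end{lemma}

\pf Let $K=C\log\mu$ if $d=2$, and $K=C$ if $d=3$. We claim that
\begin{equation}\label{tau}
|\tau_x|\le K\min(|\omega_x|,1/|a_N|).
\end{equation}
We may assume $v_x\ne0$. With $s=1/\omega_x=1/v_x-g_N\in\R$, we have $\tau_x=1/(s-a_N)$. In the complex case,
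$|s-a_N|\ge\max(|s|,|a_N|)\,|\im a_N|/|a_N|$, and (\ref{tau}) follows from Lemma \ref{green}(iii). In the
real case, either $v_x>0$ and $s\ge-|a_N|/2$, or $v_x<0$ and $s<-g_N\le-2|a_N|$. Either way
$|s-a_N|\ge\frac12\max(|s|,|a_N|)$, and
\[
\big(1+G(0)\tau_x\big)^{-1}=1-G(0)v_x=v_x(s-a_N)>0 .
\]

By (\ref{tau}), $|\tau_x|\le C$. Since $\tau_x-\omega_x=a_N\tau_x\omega_x$, we also get
\[
\Big|\tau_x-\frac{\omega_x}{1+\omega_x^2}\Big|\le CK|a_N|^{q-1}\min(|\omega_x|^q,1).
\]
By (A), both $N^dE[\omega/(1+\omega^2)]$ and $N^dE\min(|\omega|^q,1)$ are bounded. This remains true after the
replacements of the real case. The bounds on $\beta_N$ and $m$ follow.

Next, $\|G^\circ\|\le2\|G\|\le2/\mu$, so $\|U\|\le2$. From $\Gamma=G^\circ+\beta_NG^\circ UG^\circ$ we get
\[
\sup_x|\Gamma(x)-G^\circ(x)|\le2|\beta_N|\,\|G\|_2^2 .
\]
This is at most $C\mu^{-1}\log^2\mu$ if $d=2$, and $C\mu^{-1/4}$ if $d=3$. It bounds $|\Gamma(0)|$, and it
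transfers the estimates from $G$ to $\Gamma$. For $d=3$ we use here that $\psi(s)\le s^{3/2}$ and $\psi(4s)\le16\psi(s)$.

If $d=2$, we use $\psi(\alpha)\le\alpha^2$. The last two numbers in (\ref{theta}) are then at most
$Cm\|\Gamma\|_4^4$ and $m\|\Gamma\|_4^2$, and the bound on $\theta$ follows. If $d=3$, all four numbers are at most
\[
CN^3E|\xi_x|^{3/2}\le CN^3E[|\omega|^{3/2};|\omega|\le\epsilon]+C\mu^{-3/4}N^3P(|\omega|>\epsilon).
\]
Now let $N\to\infty$, $\mu\to\infty$ and $\epsilon\to0$, in this order. \qed

\begin{lemma}\label{ratio}
The operator $\lambda-H_N$ is invertible if and only if $\cD\ne0$, and then
\begin{equation}\label{RN}
R_N(\lambda)=F+\Phi(I-X\Gamma)^{-1}X\Phi=F+\cN/\cD .
\end{equation}
\end{lemma}

\pf Let $T=\beta_N+X$ be multiplication by $h^{-1}\tau_x$. Then
\begin{equation}\label{factor}
I-V_NG=(1-G(0)v)(I-TG^\circ),\qquad I-TG^\circ=(I-X\Gamma)U^{-1},
\end{equation}
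where $1-G(0)v$ is an invertible multiplication operator. This and (\ref{fred}) give the first claim. It also gives
\begin{equation}\label{krein}
R_N(\lambda)=G+G(I-V_NG)^{-1}V_NG=G+G(I-TG^\circ)^{-1}TG .
\end{equation}
Since $I+\beta_N\Gamma=U$, we have $T=\beta_N(I-X\Gamma)+XU$. Therefore
\[
(I-TG^\circ)^{-1}T=\beta_NU+U(I-X\Gamma)^{-1}XU .
\]
Insert this in (\ref{krein}) and use (\ref{fred}). \qed

\subsection{The limiting series}

Fix a large $\mu$, in the complex case. Write
\[
a=a(\lambda),\qquad\beta=\beta(a),\qquad\zeta=\lambda-\beta,\qquad\gamma=\beta\,\mathrm{tr}(G_\lambda G_\zeta).
\]
We have $\beta_N\to\beta$ and $\|G-G^\circ\|_2^2=h|G(0)|^2\to0$. So $\Gamma$, $\Phi$ and $F$ all converge to
$G_\lambda(I-\beta G_\lambda)^{-1}=G_\zeta$ in Hilbert--Schmidt norm. Also
$\Gamma(0)=\beta_N\mathrm{tr}(G^\circ\Gamma)\to\gamma$.

For distinct $x_1,\dots,x_n\in\T$, take the matrix with entries $G_\zeta(x_j-x_l)$ off the diagonal and
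$\gamma$ on it. Let $d_n$ be its determinant. Let $k_n$ be defined from it in the same way as $k(S)$, with
$G_\zeta$ in place of $\Phi$. As step functions on $\T^n$, set equal to 0 where two points share a cell,
$\det\Gamma_S\to d_n$ and $k(S)\to k_n$ in measure.

Let $I_n$ be the off-diagonal multiple integral with respect to $M^a$. If $f$ is constant on products of
dyadic cubes of a given size, and vanishes when two of the cubes coincide, then
\[
I_n(f)=\sum f(Q_1,\dots,Q_n)M^a(Q_1)\cdots M^a(Q_n).
\]
This extends to $L^2$ by continuity. For other $f$ we set $I_n(f)=\lim_{K\to\infty}I_n([f]_K)$, when the limit
exists in $L^1(P)$.

\begin{lemma}\label{limit}
The integrals $I_n(d_n)$ and $I_n(k_n)$ exist, and the series
\[
\cD^\mu=1+\sum_{n\ge1}\frac{(-1)^n}{n!}I_n(d_n),\qquad
\cN^\mu=\sum_{n\ge1}\frac{(-1)^{n-1}}{n!}I_n(k_n)
\]
converge in $L^1(P)$. As $N\to\infty$, $(\cD,\cN)\to(\cD^\mu,\cN^\mu)$ in law, jointly for all large integers $\mu$.
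For the canonical potentials the convergence holds in probability. Finally, $E|\cD^\mu-1|\to0$ as $\mu\to\infty$.
\end{lemma}

\pf Fix $n$. Let $f_N$ be either of the two lattice integrands, and let $f$ be its limit. For a symmetric
dyadic step function $f'$ as above, $J_n(f')$ is a fixed polynomial in the sums $\sum_{x\in Q}\xi_x$. By Lemma
\ref{lnoise} it converges to $I_n(f')/n!$. Such step functions are dense among symmetric functions in $L^2$, and
$E\|J_n(\cdot)\|^2\le m^n\|\cdot\|_{L^2}^2$. Since $[f_N]_K\to[f]_K$ in $L^2$, it follows that
$J_n([f_N]_K)\to I_n([f]_K)/n!$. All these limits hold jointly, in the sense stated in the lemma.

We claim that
\begin{equation}\label{ui}
\lim_{K\to\infty}\limsup_NE\|J_n(f_N-[f_N]_K)\|=0 .
\end{equation}
By Hadamard's inequality and (\ref{cof}),
\[
\|f_N(S)\|^2\le C_n\prod_{x\in S}\Big(1+\sum_{x'\in S\setminus\{x\}}|\Gamma(x-x')|^2\Big).
\]
Apply (\ref{sym}) to $f_N-[f_N]_K$, and expand this product into graphs. Write $\Gamma_e$ for the value of $\Gamma$
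on an edge $e$. For each graph and any $K_0\ge1$,
\[
\one(\|f_N\|>K)\prod_e|\Gamma_e|^2\le K_0^{2n}\one(\|f_N\|>K)+\sum_{e'}\one(|\Gamma_{e'}|>K_0)\prod_e|\Gamma_e|^2 .
\]
The first term contributes at most $K_0^{2n}m^n$ times the Lebesgue measure of $\{\|f_N\|>K\}$. This vanishes as
$N\to\infty$ and then $K\to\infty$. The other terms are integrated as in Lemma \ref{main}. All factors are bounded,
and one of them is replaced by
\[
m\int_\T|\Gamma|^2\one(|\Gamma|>K_0)\qquad\mbox{or}\qquad
\Big(\iint\psi(\alpha)\one(|\Gamma|>K_0)\,d\rho\,d\rho\Big)^{1/2}.
\]
We check that both vanish as $N\to\infty$ and then $K_0\to\infty$. For the first, this holds because $\Gamma$
converges in $L^2$. If $d=2$, the double integral is at most $m^2K_0^{-4}\|\Gamma\|_8^8$. If $d=3$, we split it
according to whether $\min(|\xi|,|\xi'|)\le\epsilon$. On that part we use Lemma \ref{small}, and on the rest we use
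$\psi(\alpha)\le\alpha$. The result is at most
\[
CN^3E[|\xi_x|^{3/2};|\xi_x|\le\epsilon]+\epsilon^{-2}m^2\int_\T|\Gamma|^2\one(|\Gamma|>K_0).
\]
Here $\xi_x=\phi_{a_N}(\omega_x)-h\beta_N$, and $\phi_{a_N}(y)$ is comparable to $y$ when either is small. So by (A) the
first term is small for small $\epsilon$. This proves (\ref{ui}).

By (\ref{ui}) and Fatou's lemma, $I_n([f]_K)$ is Cauchy in $L^1(P)$, and $J_n(f_N)\to I_n(f)/n!$. By Lemmas
\ref{main} and \ref{small}, the terms of the lattice series decay geometrically in $L^1(P)$, uniformly in large $N$.
Fatou's lemma gives the same bounds for the limits. The remaining claims follow. \qed

\section{Proof of Theorem \ref{t1}}

By Skorokhod's theorem we may assume that the convergence in Lemma \ref{limit} is almost sure. For the canonical
potentials we achieve this by passing to subsequences instead. Almost surely $\cD^\mu\ne0$ for infinitely many
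integers $\mu$. For each of them, Lemma \ref{ratio} shows that $R_N(i\mu)$ converges in Hilbert--Schmidt norm to
\begin{equation}\label{formula}
R(i\mu)=G_\zeta+\cN^\mu/\cD^\mu .
\end{equation}
For nonreal $z$ and $\lambda$, the resolvent identity gives
\[
R_N(z)-R_{N'}(z)=\big(I+(\lambda-z)R_N(z)\big)\big(R_N(\lambda)-R_{N'}(\lambda)\big)\big(I+(\lambda-z)R_{N'}(z)\big).
\]
Since $\|R_N(z)\|\le1/|\im z|$, it follows that $R_N(z)$ converges in Hilbert--Schmidt norm for every nonreal $z$.
The limit $R(z)$ satisfies the resolvent identity, and $R(z)^*=R(\bar z)$. It is determined by (\ref{formula}). So
it is a measurable function of the noise, and this function does not depend on the choice of potentials.

Such a family is the resolvent of a self-adjoint operator $H$ as soon as the common null space of the $R(z)$ is
trivial. To prove this, fix $k$ and let $\lambda=i\mu$. For the lattice character $e_k$, (\ref{RN}) gives
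\begin{equation}\label{mode}
\langle e_k,R_N(\lambda)e_k\rangle=\hat F(k)+\hat\Phi(k)^2Z_k,\qquad Z_k=\langle e_k,(I-X\Gamma)^{-1}Xe_k\rangle .
\end{equation}
Convolution with $e_k$ is the projection onto $e_k$. So $|\cD Z_k|=\|\cN[e_k]\|_{HS}$, and Lemmas \ref{main} and
\ref{small} give $E|\cD Z_k|\le C\log\mu$. Now let $N\to\infty$ and then $\mu\to\infty$. We have
$|\hat\Phi(k)|\le2/\mu$, $\lambda\hat F(k)\to1$, and $\cD\to1$ in probability. Hence
\[
\langle e_k,i\mu R(i\mu)e_k\rangle\to1\quad\mbox{in probability as }\mu\to\infty .
\]
Let $\Pi$ be the projection onto the orthogonal complement of the null space. Then $R(i\mu)=\Pi R(i\mu)\Pi$ and
$\|\mu R(i\mu)\|\le1$. So the left side is at most $\|\Pi e_k\|_2^2$ in absolute value. Thus almost surely
$\Pi e_k=e_k$ for all $k$, and $\Pi=I$. Together with Lemma \ref{lnoise}(ii), this proves (a) and (b).

Passing to the limit in (\ref{RN}) gives $\cD^\mu(R(i\mu)-G_\zeta)=\cN^\mu$ almost surely. Also $E\cD^\mu=1$ and
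$E\cN^\mu=0$. If $H$ is deterministic, then $R(i\mu)=G_\zeta$, so $H=\Delta+\beta$ and $\beta$ is real. But
\[
\im\beta=\im a\int\frac{1+y^2}{|1-ay|^2}\,\kappa(dy),
\]
and $\im a\ne0$. So $\kappa=0$, which proves (c). \qed

\section{Proof of Theorem \ref{t2}}

\subsection{Convergence of the heat equation}

We first show that the largest eigenvalue $\ell_N$ of $H_N$ satisfies
\begin{equation}\label{top}
\lim_{\mu\to\infty}\limsup_NP(\ell_N\ge\mu)=0 .
\end{equation}
Use the real case of Section \ref{frame}. By (B) and Lemmas \ref{main} and \ref{small}, it is enough to show that
$\ell_N<\mu$ when no $v_x$ has been replaced and $\sum_{n\ge1}|\cD_n|<1$.

Let the vector $(\tau'_x)$ move along the line segment from $0$ to $(E\tau_x)$, and then along the segment from
$(E\tau_x)$ to $(\tau_x)$. By Lemma \ref{small} and convexity, $1+G(0)\tau'_x>0$ throughout. So the masses
$v'_x=\tau'_x/(1+G(0)\tau'_x)$ define a continuous path of self-adjoint matrices from $\Delta_N$ to $H_N$. By
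(\ref{factor}), $\mu$ is an eigenvalue at a point of this path only if $I-h^{-1}\tau'G^\circ$ is singular. On the
first segment this operator is $I-s\beta_NG^\circ$ with $0\le s\le1$, which is invertible. On the second it is
$(I-sX\Gamma)U^{-1}$, and
\[
\det(I-sX\Gamma)=1+\sum_{n\ge1}s^n\cD_n\ne0 .
\]
The eigenvalues start below $\mu$ and never reach it. This proves (\ref{top}).

By the Stone--Weierstrass theorem, norm convergence of $R_N(\pm i)$ implies norm convergence of $f(H_N)$ to $f(H)$,
uniformly for $f$ in compact subsets of $C_0(\R)$. With (\ref{top}), this shows that $H$ is almost surely bounded
above. Now take $f(r)=e^{tr}\chi(r)$, where $\chi$ is continuous, equal to 1 for $r\le\mu$, and equal to 0 for
$r\ge\mu+1$. Letting $\mu\to\infty$ gives the convergence of $e^{tH_N}$. These operators preserve positivity, and hence
so does the limit. The claims about canonical potentials follow from Lemma \ref{lnoise}(ii) and Theorem \ref{t1}(b).
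This proves (a).

\subsection{Blow-up for $d=3$ and $p\ge3/2$}

Let $Y_x$ be the total mass of the atoms in $Q_x$ that are larger than $1/N$. Its mean is $CN^{p-4}\le CN^{-3/p}$. The
compensated sum $S_x$ of the other atoms in $Q_x$ satisfies $Ee^{-sS_x}\le e^{Chs^p}$. Taking $s=N^{3/p}$, we find that
with probability tending to 1,
\begin{equation}\label{good}
\omega_x\ge Y_x-CN^{-3/p}\log N\qquad\mbox{for all }x .
\end{equation}
We work on this event. Since $3/p>3/2$, for large $N$ we have $g_N\omega_x\ge-1/2$. Therefore $V_N\ge-N^{3/2}$ and
$|v_x|\le2\min(|\omega_x|,1/g_N)$. Using $P(|\omega|>y)\le Chy^{-p}$, we see that the expectation of $\|V_N\|_2^2$ on
this event is at most $CN^{1+p}\le CN^3$.

Suppose that two distinct sites satisfy $|x-x'|\le r$ and $\omega_x,\omega_{x'}\ge y$, where $y=2r/c_0$ and $r$ is small.
Let $v^*=y/(1+g_Ny)$. Then
\[
H_N\ge\Delta_N+N^3v^*\one_{\{x,x'\}}-N^{3/2}.
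\]
By the Birman--Schwinger principle, $\Delta_N+N^3v^*\one_{\{x,x'\}}$ has an eigenvalue in $[\mu,\infty)$ if
$v^*(G_{N,\mu}(0)+G_{N,\mu}(x-x'))\ge1$. This means
\[
1/y\le a_N(\mu)+G_{N,\mu}(x-x').
\]
By Lemma \ref{green}(iv), the right side is at least $c_0/r-C\sqrt\mu$. Hence
\begin{equation}\label{pair}
\ell_N\ge cr^{-2}-N^{3/2}.
\end{equation}

We now find such sites. Let $C_1=\max(1,3/c_0)$, and let $r\in[10/N,N^{-0.9}]$ be a power of 2. The atoms with mass in
$(C_1r,2C_1r]$ form a Poisson process of intensity $cr^{-p}\ge cr^{-3/2}$. Choose at least $cr^{-3}$ disjoint pairs of
cubes of side $r/20$, so that points in the two cubes of a pair are at distance between $r/4$ and $r/2$. Both cubes of a
given pair contain such an atom with probability at least $cr^3$. So this occurs for some pair with probability at least
$c$. Different values of $r$ use disjoint ranges of masses, so they are independent, and their number tends to infinity.
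Thus, with probability tending to 1, it occurs for some $r$. The two atoms lie in distinct cells, and by (\ref{good}) these
cells have the required properties. So (\ref{pair}) gives $\ell_N\ge cN^{1.8}$.

The normalized top eigenfunction is nonnegative and at most $N^{3/2}$, so its integral is at least $N^{-3/2}$. Hence
\[
\|u_N(t)\|_2\ge\|u_N(t)\|_1=\langle1,e^{tH_N}1\rangle\ge N^{-3}e^{t\ell_N}\to\infty .
\]
Let $\Pi$ be the spectral projection of $H_N$ onto $(N^{1.7},\infty)$. Since $H_N1=V_N$, we have
$\|\Pi1\|_2\le N^{-1.7}\|V_N\|_2\to0$ in probability. Finally,
\[
\|u_N(t)\|_1=\langle1,u_N(t)\rangle\le e^{tN^{1.7}}+\|\Pi1\|_2\,\|u_N(t)\|_2 .
\]
Dividing by $\|u_N(t)\|_2$ proves (b). \qed

\section{Uniqueness of the Characteristics}

In this section and the next, $d=2$.

\begin{lemma}\label{unique}
The law of $H$ determines $(b,\kappa)$.
\end{lemma}

\pf Take potentials satisfying (A). Let $\lambda=i\mu$, $\beta=\beta(a(\lambda))$, and
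\[
A_N=\lambda^2\langle1,R_N(\lambda)1\rangle-\lambda,\qquad A=\lambda^2\langle1,(\lambda-H)^{-1}1\rangle-\lambda .
\]
By (\ref{mode}), $A_N=(\lambda^2\hat F(0)-\lambda)+\lambda^2\hat\Phi(0)^2Z_0$. As $N\to\infty$, the two deterministic
coefficients tend to $\lambda\beta/\zeta$ and $\lambda^2/\zeta^2$. These equal $\beta$ and 1, up to errors
$O(\mu^{-1}\log^4\mu)$.

The first term of the series for $\cD Z_0$ is $Z=\sum_x\xi_x$. It is centered, and $E|Z|^2=m\le C\log^2\mu$. By Lemmas
\ref{main} and \ref{small}, for large $\mu$ and then large $N$,
\[
E|\cD-1|+E|\cD Z_0-Z|\le\mu^{-1/5}.
\]
So, outside an event of probability at most $\mu^{-1/20}$, both $|\cD-1|$ and $|\cD Z_0-Z|$ are at most $\mu^{-1/10}$, and
$|Z|\le\mu^{1/20}$. There we have $|A_N-\beta-Z|\le C\mu^{-1/20}$. With $K=\mu^{1/40}$, it follows that
\[
\big|E[A_N]_K-\beta\big|\le CK\mu^{-1/20}+K^{-1}E|\beta+Z|^2\le C\mu^{-1/50}.
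\]
Letting $N\to\infty$, we get $|E[A]_K-\beta(a(i\mu))|\le C\mu^{-1/50}$.

Now suppose that two pairs of characteristics give the same law of $H$. Let $\beta_1,\beta_2$ be their functions
(\ref{beta}). Then $(\beta_1-\beta_2)(a(i\mu))=O(\mu^{-1/50})$. The function $f(a)=(\beta_1(a)-\beta_2(a))/a^2$ is analytic and
bounded for $\im a<-1/16$. So it is Lipschitz for $\im a\le-1/10$. By Lemma \ref{green}(iii),
\[
a(i\mu)=c_2-\frac{\log\mu}{4\pi}-\frac i8+O(e^{-c\sqrt\mu}).
\]
Hence $|f(-s-i/8)|\le Ce^{-cs}$ for large $s$, and
\[
\int_\R\frac{\log|f(s-i/8)|}{1+s^2}\,ds=-\infty .
\]
A bounded analytic function on a half-plane with this property vanishes identically \cite[Chapter II]{gar}. So
$\beta_1=\beta_2$. After the substitution $y=1/s$, formula (\ref{beta}) is the Nevanlinna representation of $\beta$, which
is unique. \qed

\section{Proof of Theorem \ref{t3}}

Theorem \ref{t1} shows that (ii) implies (i). For the converse, we must rule out disorder that is too strong. If it were
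too strong, there would be a smaller box on which it has order 1. We will show that the operator on this box converges both
to a nontrivial $H$ and to $\Delta$.

\subsection{A smoothing estimate}

For lattice functions write $\|f\|_{(s)}=\|(1-\Delta_N)^{s/2}f\|_2$.

\begin{lemma}\label{smooth}
Under (A), the norms of $R_N(i)$ from $\|\cdot\|_{(-2/3)}$ to $\|\cdot\|_{(2/3)}$ are tight.
\end{lemma}

\pf Let $S=(1-\Delta_N)^{1/3}$ and $\lambda=i\mu$. By (\ref{RN}),
\[
SR_N(\lambda)S=SFS+\cN[S\Phi]/\cD .
\]
By Lemma \ref{green}(i), $\|SFS\|\le C$ and $\|S\Phi\|_2^2\le C\sum_k(1+|k|^2)^{-4/3}\le C$. Given $\epsilon>0$, choose $\mu$
so that $P(|\cD|<1/2)\le\epsilon$ for large $N$. By Lemma \ref{main}, $\|SR_N(\lambda)S\|$ is then bounded by a constant
depending on $\epsilon$, outside an event of probability $2\epsilon$. Now use
\[
R_N(i)=R_N(\lambda)+(\lambda-i)R_N(\lambda)^2+(\lambda-i)^2R_N(\lambda)R_N(i)R_N(\lambda).\qed
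\]

\subsection{Choice of a scale}

Assume (i). The unit ball is compact and metrizable in the weak operator topology, so we may suppose for a moment that the
convergence is almost sure. The identity $\|R_N(\pm i)f\|_2^2=|\im\langle f,R_N(i)f\rangle|$ holds for the limit too. So
$R_N(\pm i)$ converges strongly, and hence $f(H_N)1\to f(H')1$ for all $f\in C_0(\R)$. Given any $K_N\to\infty$, let
$u=\one_{[-K_N,K_N]}(H_N)1$. It follows that $E\|u-1\|_2^2\to0$. Also $\|H_Nu\|_2\le K_N$. By translation invariance,
\begin{equation}\label{approx}
E|u(x)-1|^2\to0,\qquad E|H_Nu(x)|^2\le K_N^2,
\end{equation}
and neither expectation depends on $x$. We have
\[
v_xu(x)=N^{-2}H_Nu(x)-N^{-2}\Delta_N(u-1)(x).
\]
Taking $K_N=N$, we conclude that $v\to0$ in probability.

For $3\le n\le N$, keep the law of $v$ that belongs to $N$, and define
\[
r_n=\frac v{1-(g_n+i)v},\qquad\Sigma_N(n)=n^2|Er_n| .
\]
If $\omega'=v/(1-g_nv)$, then $r_n=(\omega'+i\omega'^2)/(1+\omega'^2)$. So a bound on $\Sigma_N(n)$ is a bound on the two
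quantities in (A), for the lattice $\Lambda_n$. We will prove that
\begin{equation}\label{bdd}
\sup_N\Sigma_N(N)<\infty .
\end{equation}
Suppose for now that this holds. Since $\Rh$ is compact, every subsequence has a further subsequence satisfying (A). By
Theorem \ref{t1}, $H'$ has the law of the corresponding $H$. By Lemma \ref{unique}, the pair $(b,\kappa)$ does not depend on
the subsequence. So (A) holds. The last sentence of Theorem \ref{t3} follows from Theorem \ref{t1}(b) and Lemma \ref{unique}.

To prove (\ref{bdd}), note that $|r_n|\le1$, $|r_n|^2=\im r_n$, and $r_{n'}-r_n=(g_{n'}-g_n)r_nr_{n'}$. If $n\le n'\le2n$, then
$|g_{n'}-g_n|\le C$. So $|r_{n'}|\le C|r_n|$ and $|r_{n'}-r_n|\le C\,\im r_n$. Therefore
\begin{equation}\label{double}
\Sigma_N(n')\le C_2\Sigma_N(n),\qquad n\le n'\le2n .
\end{equation}
Suppose that $\Sigma_N(N)\to\infty$ along a subsequence. Let $n=n_N$ be the least $n\ge3$ with $\Sigma_N(n)\ge1$. Since $v\to0$
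in probability, $n\to\infty$. By (\ref{double}), $\Sigma_N(n)\le C_2$ and $N/n\to\infty$.

Take a box of $n\times n$ sites in $\Lambda_N$ and identify it with $\Lambda_n$. Let $H^{(n)}=\Delta_n+n^2v$, with periodic boundary
conditions, and let $R^{(n)}=(i-H^{(n)})^{-1}$. Along a further subsequence, these operators satisfy (A), with
$|b+i\kappa(\Rh)|\ge1$. So they converge in law to an operator $H$ with nonzero characteristics. Zero characteristics give
$\Delta$. By Lemma \ref{unique}, we will reach a contradiction if we show that $H=\Delta$ almost surely.

\subsection{The operator on the small box}

Take $K_N=N/n$ in (\ref{approx}). Regard $u$ and $f=(n/N)^2H_Nu$, restricted to the box, as functions on $\Lambda_n$. From now on
all norms refer to $\Lambda_n$. By (\ref{approx}),
\[
E\|u-1\|_2^2\to0,\qquad E\|f\|_2^2\to0 .
\]
Away from the boundary of the box, $H^{(n)}u=f$. So for real $\chi\in C_c^\infty((0,1)^2)$ and large $n$,
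\begin{equation}\label{local}
\chi u=R^{(n)}\big(\chi(iu-f)-[\Delta_n,\chi]u\big).
\end{equation}
The commutator is given by
\[
[\Delta_n,\chi]u(x)=u(x)\Delta_n\chi(x)+n^2\sum_{x'\sim x}(\chi(x')-\chi(x))(u(x')-u(x)).
\]
Its norm from $\|\cdot\|_{(1)}$ to $\|\cdot\|_{(0)}$ is at most $C\|\chi\|_{C^2}$. It is antisymmetric, so the same bound holds from
$\|\cdot\|_{(0)}$ to $\|\cdot\|_{(-1)}$. By interpolation, for any lattice function $\varphi$,
\begin{equation}\label{comm}
\|[\Delta_n,\chi]\varphi\|_{(-2/3)}\le C\|\chi\|_{C^2}\|\varphi\|_{(1/3)}
\le C\|\chi\|_{C^2}\|\varphi\|_{(2/3)}^{1/2}\|\varphi\|_2^{1/2}.
\end{equation}

Fix $\chi$. Choose smooth cutoffs $0\le\chi_j\le1$, $j\ge0$, supported in a fixed compact subset of $(0,1)^2$. We require that
$\chi_0=1$ near the support of $\chi$, that $\chi_{j+1}=1$ within distance $c2^{-j}$ of the support of $\chi_j$, and that
$\|\chi_j\|_{C^2}\le C4^j$. Let $J$ be the largest integer with $c2^{-J}\ge1/n$. For $j<J$ we have
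$[\Delta_n,\chi_j]u=[\Delta_n,\chi_j](\chi_{j+1}u)$.

Let $B$ be the maximum of 1, $\|u\|_2$, $\|f\|_2$, and the norm of $R^{(n)}$ in Lemma \ref{smooth}. Then $B$ is tight. Put
$X_j=1+\|\chi_ju\|_{(2/3)}$. By (\ref{local}) and (\ref{comm}),
\[
X_j\le C4^jB^2X_{j+1}^{1/2},\qquad j<J .
\]
Trivially $X_J\le CnB$, and $2^J\ge cn/2$. Iterating, we get
\[
X_0\le(CnB)^{2^{-J}}\prod_{j<J}(C4^jB^2)^{2^{-j}}\le CB^5 .
\]
So $\|\chi_0(u-1)\|_{(2/3)}$ is tight, while $\|\chi_0(u-1)\|_2\to0$ in probability. The argument of $R^{(n)}$ in (\ref{local}) equals
\[
(i-\Delta_n)\chi+\chi\big(i(u-1)-f\big)-[\Delta_n,\chi]\big(\chi_0(u-1)\big).
\]
By (\ref{comm}), the last two terms tend to 0 in probability in $\|\cdot\|_{(-2/3)}$. Therefore
\[
\|R^{(n)}(i-\Delta_n)\chi-\chi\|_2\to0\quad\mbox{in probability.}
\]
Hence $(i-H)^{-1}(i-\Delta)\chi=\chi$ almost surely. The law of $H^{(n)}$ is invariant under lattice translations, so the same holds
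for every translate of $\chi$ on $\T$. By a partition of unity, it holds for every $e_k$. Thus $H=\Delta$ almost surely. This
contradiction proves (\ref{bdd}), and with it Theorem \ref{t3}. \qed

\subsection{Proof of Corollary \ref{cor}}

Here $v$ has the law of $N^{-2/p}Z-s_N$, where $s_N=c_N/N^2$ and $Z=L(\T)$. The variable $Z$ takes both signs, and its density is
asymptotic to $cz^{-1-p}$ as $z\to+\infty$. If (i) holds, then $N^2E\min(\omega^2,1)\le C$ by Theorem \ref{t3}. We have
$|\omega|\ge\frac12\min(|v|,1/g_N)$ and $P(|v|\ge|s_N|)\ge c$. So $s_N=O(1/N)$. But $|\omega|\ge1$ whenever
$1/(g_N+1)\le v\le1/(g_N-1)$. This interval has length of order $g_N^{-2}$, and on it the density of $v$ is at least
$cN^{-2}g_N^{1+p}$. Therefore $N^2P(|\omega|\ge1)\ge cg_N^{p-1}\to\infty$, a contradiction. \qed

\appendix
\section{A Derivation of the Green Function Estimates}

We prove Lemma \ref{green}. We have $\hat G(k)=1/(\lambda+\epsilon_N(k))$, where
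\[
16|k|^2\le\epsilon_N(k)=4N^2\sum_{j=1}^d\sin^2(\pi k_j/N)\le4\pi^2|k|^2,
\]
and $\epsilon_N(k)\to4\pi^2|k|^2$. The lattice characters are orthonormal, and each converges in $L^2$ to the corresponding character
of $\T$. So (i) follows from Parseval's identity and dominated convergence.

For $d=2$, (ii) is the Hausdorff--Young inequality. For $d=3$ and $s\ge1$, use $\psi(s|G|^2)\le s|G|^2$. For $0<s<1$, write
$G=G'+G''$, where $G'$ contains the modes with $|k|\le s^{-1/2}$. The Hausdorff--Young inequality gives $\|G'\|_4^4\le Cs^{-1/2}$,
and Parseval's identity gives $\|G''\|_2^2\le Cs^{1/2}$. Hence
\[
\int_\T\psi(s|G|^2)\le Cs^2\|G'\|_4^4+Cs\|G''\|_2^2\le Cs^{3/2}.
\]

The Fourier coefficients of $G_{N,\lambda}-G_{N,1}$ are bounded by $C\mu(\mu+|k|^2)^{-1}(1+|k|^2)^{-1}$. This is summable, so
$a_N(\lambda)$ converges to the value at 0 of the continuous kernel of $G_\lambda-G_1$. The kernel of $G_\lambda$ is the periodization
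of $(2\pi)^{-1}K_0(\sqrt\lambda|x|)$ if $d=2$, where $K_0$ is the modified Bessel function, and of $e^{-\sqrt\lambda|x|}/(4\pi|x|)$ if
$d=3$. Expanding at $x=0$ gives (iii), since the other translates contribute $O(e^{-c\sqrt\mu})$.

For $d=3$, the sum over $k$ of the bound on the Fourier coefficients is at most $C\sqrt\mu$. This is the first part of (iv). Finally,
$G_{N,1}(x)=\int_0^\infty e^{-t}p_t(x)\,dt$, where $p_t$ is the kernel of $e^{t\Delta_N}$. The Gaussian lower bound for simple random
walk gives $p_t(x)\ge ct^{-3/2}$ when $N^{-2}\le|x|^2\le t$. Integrating over $|x|^2\le t\le2|x|^2$ gives the second part. \qed

\end{document}
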